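\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\bC}{\mathbb C}\nc{\bZ}{\mathbb Z}\nc{\bN}{\mathbb N}\nc{\bP}{\mathbb P}
\nc{\bE}{\mathbb E}\nc{\bF}{\mathbb F}\nc{\kk}{\Bbbk}
\nc{\bv}{\mathbf v}\nc{\bw}{\mathbf w}\nc{\sT}{\mathsf T}
\nc{\cA}{\mathcal A}\nc{\cC}{\mathcal C}\nc{\cH}{\mathcal H}\nc{\cI}{\mathcal I}
\nc{\cR}{\mathcal R}\nc{\cS}{\mathcal S}\nc{\cV}{\mathcal V}
\nc{\g}{\mathfrak g}\nc{\fp}{\mathfrak p}\nc{\fn}{\mathfrak n}\nc{\fL}{\mathfrak L}\nc{\fm}{\mathfrak m}
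\nc{\la}{\lambda}\nc{\al}{\alpha}\nc{\ep}{\epsilon}\nc{\vp}{\varphi}
\nc{\tR}{\widetilde R}\nc{\hV}{\widehat V}\nc{\git}{/\!\!/}
\nc{\eu}{\operatorname{eu}}\nc{\Hom}{\operatorname{Hom}}\nc{\Frac}{\operatorname{Frac}}
\nc{\Tr}{\operatorname{Tr}}\nc{\GrTr}{\operatorname{GrTr}}\nc{\pt}{\mathrm{pt}}

\title{Quantum and K-theoretic Hikita conjectures for arbitrary quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the refined quantum Hikita conjecture of Dinkins, Karpov and Krylov for every quiver gauge theory, in cohomology and in K-theory. It identifies the module of graded traces of the quantized Coulomb branch with the Calabi--Yau specialization of the quasimap quantum $D$-module of the Nakajima variety. We deduce the quantized K-theoretic Hikita conjecture of Dumanski and Krylov for all quivers. Along the way, we present the unspecialized quantum $D$-module as a twisted cocenter of an integral shuffle algebra.
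\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Three-dimensional mirror symmetry pairs two spaces built from a quiver $Q$ with dimension vector $\bv$ and framing vector $\bw$. One is the Nakajima variety $X$, which depends on a stability parameter $\nu$. The other is the Coulomb branch of \cite{BFN18}, which comes with a quantization $\cA$. Conjectures of Hikita type predict that the cohomology and K-theory of $X$, classical or quantum, can be read off from $\cA$.

\subsection{Homological and K-theoretic Hikita conjectures}

Let $\bE$ be cohomology or K-theory, and let $\cA$ be the corresponding quantized Coulomb branch. Let $G$ be the gauge group, $F$ a flavor torus, and $\sT=F\times\bC^\times_\hbar$. The ring $R=\bE_{G\times\sT}(\pt)$ maps to $\bE_\sT(X)$ and to the $B$-algebra of $\cA$. The \emph{quantized Hikita conjecture} asks for an isomorphism of $R$-algebras
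\begin{equation}\label{eq:hikita}
\bE_\sT(X)\simeq B^\nu(\cA).
\end{equation}
In cohomology this is Nakajima's strengthening of the conjecture of \cite{Hik}; see \cite{KTWWY}. In K-theory it is \cite[Conjecture 4.1]{DK}.

Building on \cite{KTWWY}, Dumanski and Krylov \cite{DK} proved both versions at $\hbar=0$ for ADE quivers, with restrictions on $\bw$ in types $E_7$ and $E_8$. The Jordan quiver is treated in \cite{KS}. The preprint \cite{OAI} proves the homological version at $\hbar=0$ for all quivers, and by the reduction in \cite{DK} this gives the K-theoretic version at $q=e^\hbar=1$. Varagnolo and Vasserot \cite{VV} construct a surjection $B^\nu(\cA)\to H^*_\sT(X)$ for the framing torus and the standard stability (see also \cite{BT}). It is bijective by the dimension bound of \cite{OAI}.

Our first result includes K-theory with the parameter $q$, over the whole parameter space.

\begin{thmx}[See Theorem \ref{thm:B-algebra}]\label{thmA}
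Let $Q$ be any finite quiver, possibly with loops and multiple arrows. For all $\bv,\bw$, every flavor torus and every regular $\nu$, the isomorphism \eqref{eq:hikita} holds in cohomology and in K-theory. Thus Conjectures 2.1 and 4.1 of \cite{DK} are true in full.
\end{thmx}

\subsection{Quantum Hikita conjecture}

Our main subject is a deformation of \eqref{eq:hikita} by K\"ahler parameters $z$. Kamnitzer, McBreen and Proudfoot \cite{KMP} deformed $B^\nu(\cA)$ to the module of graded traces $\GrTr(\cA)$, and conjectured that it is a specialization of the quantum $D$-module of $X$. Dinkins, Karpov and Krylov \cite[Section 1.3]{DKK} refined this using quasimaps. Let $\hV(\tau)$ be the capped vertex with descendant $\tau\in R$, and let $\ep$ be the weight of the rotation of $\bP^1$.

\begin{conj}[\cite{DKK}; see Section \ref{ss:quantum} for definitions]\label{conj}
The maps
\[
\bE_\sT(X)[[z]]\xleftarrow{\ \hV|_{\ep=\hbar}\ }R[[z]]\longrightarrow\GrTr(\cA)
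\]
are surjective and have the same kernel.
\end{conj}

Both targets inherit their $D$-module structure from $R[[z]]$, so the conjecture gives an isomorphism of $D$-modules (of $q$-difference modules in K-theory). The K-theoretic form was proposed in \cite[Section 1.5]{DK}; for hypertoric varieties see \cite{Zho}.

In \cite{DKK} the homological form is proved for ADE quivers with minuscule framing and for the Jordan quiver. The method matches vertex functions at fixed points with characters of modules, and it requires $X^F$ to be finite.

\begin{thmx}[See Theorem \ref{thm:quantum}]\label{thmB}
Conjecture \ref{conj} holds, in cohomology and in K-theory, for every finite quiver, all $\bv,\bw$, every flavor torus and every generic $\nu$.
\end{thmx}

The product of determinants is generic. We make no assumption on $X^F$, and the theory need not be ``good or ugly''. As an application, we find the dimension of the space of twisted traces on homological Coulomb branches at all values of the flavor parameters (Corollary \ref{cor:rational}).

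\subsection{A presentation of the quantum $D$-module}

We compare the two sides through a third object, which makes sense for independent $\ep$ and $\hbar$. Let $\cS$ be the algebra generated by symmetric polynomials under the preprojective shuffle product $*$, with no equivariant parameter inverted.

\begin{thmx}[See Theorem \ref{thm:cocenter}]\label{thmC}
The quasimap quantum $D$-module of $X$ is the completed quotient of the framed component $\cS_{(\bv,1)}$, with $\ep$ and $z$ adjoined, by the relations
\[
\vp*\vp'=z^d\,\vp'*\vp(x-\ep),\qquad \vp\in\cS_{(d,0)},\quad\vp'\in\cS_{(\bv-d,1)}.
\]
\end{thmx}

\subsection{Outlines of proofs}

\subsubsection{Upper bound}
After inverting the equivariant parameters, the kernel of $R\to\bE_\sT(X)$ consists of sums of destabilizing shuffle products. An elementary division algorithm (Proposition \ref{prop:division}) shows that no denominators are needed. Hence the module in Theorem \ref{thmC} has $n=\dim H^*(X)$ generators. Vertex functions satisfy its relations, which proves Theorem \ref{thmC}. At $\ep=\hbar$ the same relations become trace relations between monopole operators, so $\GrTr(\cA)$ is a quotient of the specialized quantum $D$-module.

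\subsubsection{Lower bound}
We attach a graded trace on $\cA$ to each class in a basis of $H^*(X^F)$. It is an explicit series of integrals over projective toric varieties. The Bia\l ynicki-Birula decomposition shows that these $n$ traces are independent.

\subsubsection{Relation to previous results}
The algebra $\cS$ is the shuffle form of the loop-nilpotent Hall algebra of Jindal and Negu\c t \cite{JN1,JN2}. Maps from shuffle algebras to Coulomb branches appear in \cite{FT,Tsy,JN1,JN2,MW}, and we reprove the version we need. The division algorithm is modelled on the freeness argument of Milnor and Moore \cite{MM}. Our traces are a formal analogue of the sphere trace of Gaiotto and Okazaki \cite{GO}. The Lagrangian subspaces that enter them also appear in \cite{Web,VV}. The use of complementary monopoles to pass from generic to regular $\nu$ has a precedent, at $\hbar=0$, in \cite{OAI}.

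The main external inputs are Kirwan surjectivity \cite{MN} and Negu\c t's generation theorems \cite{Neg1,Neg2}. We use no previously known case of the Hikita conjectures.

\subsection{Further directions}
We do not compare quasimap counts with Gromov--Witten invariants, so the original formulation in \cite{KMP} is not addressed. Nor do we prove the separate conjecture of \cite{DKK} on characters of Verma modules.

\subsection{Organization of the paper}
Section \ref{sec:setup} fixes notation. Section \ref{sec:shuffle} studies $\cS$. Theorem \ref{thmC} is proved in Section \ref{sec:vertex}, and the traces are constructed in Section \ref{sec:traces}. Section \ref{sec:proofs} proves Theorems \ref{thmA} and \ref{thmB}.

\section{Higgs and Coulomb branches}\label{sec:setup}

We treat two cases at once, always with complex coefficients. Characters of tori are written additively. In case (H), $\bE$ is cohomology and $[w]=w$. In case (K), $\bE$ is K-theory, $[w]=1-e^{-w}$, and a ``polynomial in $x$'' means a Laurent polynomial in $e^x$. In both cases $[-w]/[w]$ is a unit. We write $\eu(L)=\prod[w]$, the product over the weights of a representation $L$. For a cocharacter $\la$, symbols such as $L^{\la\ge0}$ denote sums of weight spaces.

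\subsection{Quiver data}

Following \cite{CB}, add a vertex $\infty$ to the vertex set $Q_0$, together with $w_i$ arrows $i\to\infty$. The direction of these arrows will play no role. Put $I=Q_0\sqcup\{\infty\}$. A \emph{dimension vector} is $d\in\bN^I$ with $d_\infty\le1$. It is \emph{framed} if $d_\infty=1$. Put $v=(\bv,1)$. We omit the subscript $d$ when $d=v$.

Let $G_d=\prod_{i\in Q_0}GL_{d_i}$, with diagonal torus $T_d$ and Weyl group $W_d$. Let
\[
N_d=\bigoplus_{e\colon i\to j}\Hom(\bC^{d_i},\bC^{d_j}),\qquad Z_d=N_d\oplus N_d^*,
\]
and let $\mu_d\colon Z_d\to\g_d$ be the moment map. The torus $F$ scales each arrow $e$ by its own character $m_e$, and $\bC^\times_\hbar$ scales $N_d^*$. Put
\[
\sT=F\times\bC^\times_\hbar,\quad\kk=\bE_\sT(\pt),\quad\bF=\Frac\kk,\quad\tR_d=\bE_{T_d\times\sT}(\pt),\quad R_d=\tR_d^{W_d}.
\]

Let $\Sigma_d$ be a set of \emph{slots}, with $d_i$ slots of colour $i$. They index the coordinates $x_a$ of $T_d$, and we put $x_\infty=0$. The letter $\chi$ runs over the weights $x_b-x_a+m_e$ of $N_d$, and $\al$ runs over the roots of $G_d$. The weights of $N_d^*$ are $\hbar-\chi$.

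For $S\subset\Sigma_d$ let $|S|$ be its dimension vector and $S^c$ its complement. Define a cocharacter $\la_S$ to be $1_S$ if $\infty\notin S$, and $-1_{S^c}$ otherwise. Let $\bar\la\in\bZ^{Q_0}$ be the class in $\pi_1(G)$ of a cocharacter $\la$ of $T$. For $0\le d\le v$ put $\bar d=\bar\la_S$, where $S\subset\Sigma$ and $|S|=d$. Thus $\bar d=d$ for unframed $d$, and $\bar d=d-v$ for framed $d$.

\begin{rem}
It suffices to treat this $F$. Any flavor torus acts through it, up to a change of basis and $G$-trivial summands of $N$, which affect neither side; see \cite[proof of Proposition 2.13]{DK}. The objects in Theorems \ref{thmA} and \ref{thmB} commute with restriction of the torus, to each finite order in $z$. The convention in which $\bC^\times_\hbar$ scales $N$ and $N^*$ equally is obtained by $m_e\mapsto m_e+\hbar/2$.
\end{rem}

\subsection{Quiver varieties}

Extend the character $\nu\in\bZ^{Q_0}$ of $G$ to a linear form on $\bZ^I$ with $\nu(v)=0$. If $\nu(d)=0$, a point of $Z_d$ is \emph{semistable} if all its quotient representations have $\nu\le0$. It is \emph{stable} if the inequality is strict for proper nonzero quotients. For $d=v$ this is GIT stability for the semi-invariants $s(gy)=\nu(g)^ks(y)$, $k>0$.

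We call $\nu$ \emph{regular} if all semistable points of $\mu^{-1}(0)$ are stable, and \emph{generic} if $\nu(d)\ne0$ for $0<d<v$. For regular $\nu$ put $X=\mu^{-1}(0)^s/G$. A small generic perturbation of $\nu$ does not change $X$. We use two known facts.

\begin{itemize}
\item[(X1)] $\bE_\sT(X)$ is free over $\kk$ of rank $n=\dim H^*(X)$. It agrees with the equivariant Chow ring in case (H), and algebraic and topological K-theory agree in case (K) \cite[Theorem 7.3.5]{Nak}. The proof there, by decomposing the diagonal of the fixed locus, applies to $\sT$ and to quivers with loops.
\item[(X2)] The Kirwan map $R\to\bE_\sT(X)$ is surjective \cite[Corollary 1.5]{MN}.
\end{itemize}
Let $J$ be the kernel of the Kirwan map. Fix $\tau_1,\dots,\tau_n\in R$ lifting a basis of $\bE_\sT(X)$.

In the next two lemmas $\nu$ is generic, and $L\subset Z$ is a coordinate subspace. We write $L\git T$ for its GIT quotient with respect to $\nu|_T$, and $L^s$ for its set of $G$-stable points. The torus $\sT$ contains a subgroup contracting $Z$, so integrals over such quotients are defined by localization and lie in $\bF$. In case (K), an integral is an Euler characteristic.

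\begin{lem}\label{lem:toric}
The torus $T$ acts freely on the $T$-semistable points of $L$. If $L\git T\ne\emptyset$ and $L\subset Z^{\la\ge0}$, then $\la$ is a sum of cocharacters $\la_S$ with $\nu(|S|)>0$.
\end{lem}

\begin{proof}
At a semistable point, $\nu$ is a positive combination of linearly independent $T$-weights $w_j$ of nonzero coordinates. These have the form $x_b-x_a$, so they are the edges of a forest on $\Sigma$. Each component $S$ satisfies $\nu(|S|)=0$, so the forest is a spanning tree. Hence the $w_j$ form a basis of the character lattice, and the dual basis consists of cocharacters $\la_{S_j}$. The number $\nu(|S_j|)$ is the coefficient of $w_j$ in $\nu$, so it is positive. Finally, $\la=\sum w_j(\la)\la_{S_j}$.
\end{proof}

The following is a form of the abelianization formula of \cite{Mar,HP}.

\begin{lem}\label{lem:abelian}
Let $P\supset T$ be a parabolic subgroup preserving $L$, with Weyl group $W_P$. For $f\in\tR^{W_P}$,
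\[
\int_{L^s/P}f=\frac1{|W_P|}\int_{L\git T}f\prod_{\al\text{ a root of }\fp}[\al].
\]
\end{lem}

\begin{proof}
First let $P=G$ and $L=Z$, in case (K). For $k\gg0$, Serre vanishing identifies the integral of $fe^{k\nu}$ over $Z^s/G$ with the character of the $G$-invariants in $\bC[Z]\otimes fe^{k\nu}$. The same holds for $T$. So the claim for $fe^{k\nu}$ is the Weyl integration formula. By localization both sides are exponential polynomials in $k$, so they also agree at $k=0$. Case (H) follows by taking lowest order terms in the Riemann--Roch formula.

In general, the proper map $L^s/P\to Z^s/G$ sends $f$ to $\sum_{w\in W/W_P}w\bigl(f\eu(Z/L)/\eu(\g/\fp)\bigr)$. Apply the first case. Integration over $Z\git T$ is $W$-invariant, and $\eu(Z/L)$ is the class of $L\git T$, so the formula follows.
\end{proof}

\subsection{Coulomb branches}

Let $\cA$ be the quantized Coulomb branch of $(G,N)$ with flavor torus $F$. We recall its description from \cite[Sections 5, 6]{BFN18} and \cite[Appendix A]{BFN19}, in the conventions of \cite[Section 3]{DK}.

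Localization to the fixed points of the affine Grassmannian embeds $\cA$ in the algebra of difference operators $A=\sum_\la A_\la D^\la$. Here $A_\la\in\Frac\tR$ and $D^\la f(x)=f(x+\la\hbar)D^\la$. For variables $x,y$ of colours $i,j$ put
\[
\kappa(x,y)=\frac{\prod_{e\colon i\to j}[y-x+m_e-\hbar]}{[x-y]^{\delta_{ij}}}.
\]
For $0\le d\le v$ and $f\in R_d$, the algebra $\cA$ contains the dressed minuscule monopole operator
\[
M_{d,f}=\sum_{S\subset\Sigma,\ |S|=d}f(x_S)\prod_{a\in S,\ b\notin S}\kappa(x_a,x_b)\,D^{\la_S}.
\]
In particular $M_{v,f}=f$.

The algebra $\cA$ has a filtration $\cA_{\le\la}$ by dominant cocharacters, with graded pieces $\tR^{W_\la}[\cR_\la]$. If no $\chi$ takes opposite signs on $\la$ and $\la'$, then
\begin{equation}\label{eq:gr}
f[\cR_\la]\cdot g[\cR_{\la'}]=f(x)\,g(x+\la\hbar)\,[\cR_{\la+\la'}].
\end{equation}

We grade $\cA=\bigoplus_\beta\cA_\beta$ by giving $D^\la$ the weight $-\bar\la$. Put $\cA^k=\bigoplus_{\nu(\beta)=k}\cA_\beta$ and
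\[
B^\nu(\cA)=\cA^0/\cI^\nu,\qquad\cI^\nu=\sum_{k>0}\cA^{-k}\cA^k.
\]
With these signs, for $G=GL_1$, $N=\bC_\chi$ of gauge weight one and $\nu>0$, both sides of \eqref{eq:hikita} are $R/([\chi])$.

The next lemma is Weekes's generation theorem \cite{Wee}, with the order of the factors recorded.

\begin{lem}\label{lem:generation}
The left $R$-module $\cA$ is spanned by the products $M_{d_1,f_1}\cdots M_{d_k,f_k}$ with $k\ge0$, $0<d_r<v$ and $\nu(d_1)\ge\dots\ge\nu(d_k)$. Consequently
\begin{equation}\label{eq:ideal}
\cI^\nu=\cA^0\cap\sum_{\nu(d)>0,\ f\in R_d}R\,M_{d,f}\,\cA.
\end{equation}
\end{lem}

\begin{proof}
Let $\la$ be dominant, and put $\la_\infty=0$. Then $\la=\sum\la_{S_j}$, the sum over those $j$ for which $S_j=\{a:\la_a\ge j\}$ is proper and nonempty. These sets are nested, so \eqref{eq:gr} computes the leading term of a product of operators $M_{|S_j|,f_j}$ taken in any order.

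Fix an order. The dressing $f_j$ enters the leading term as an arbitrary symmetric polynomial in the variables of $S_j$, shifted by amounts that are constant on the level sets of $\la$. Using power sums and starting from the smallest $S_j$, we see that these polynomials and $R$ generate $\tR^{W_\la}$. Induction on $\la$ proves the first claim. An ordered product lying in $\cA^{-k}$ with $k>0$ has $\nu(d_1)>0$, which gives \eqref{eq:ideal}.
\end{proof}

We also need the following easy part of the residue description of $\cA$ (compare \cite{Kly}).

\begin{lem}\label{lem:poles}
For $A\in\cA$, every $\la$, and $K\gg0$,
\[
A_\la\prod_{\al>0}\prod_{|k|\le K}[\al+k\hbar]\ \in\ \tR\cdot\prod_{\chi(\la)<0}\prod_{k=1}^{-\chi(\la)}[\chi-k\hbar].
\]
\end{lem}

\begin{proof}
If arbitrary powers of the $[\al+k\hbar]$ are allowed, the operators with this property form an algebra. It contains all $M_{d,f}$, hence $\cA$. The factors $[\chi-k\hbar]$ are prime to the $[\al+k\hbar]$, so it remains to see that the poles are simple.

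Now $A_\la$ is the coefficient of a fixed point in an equivariant class on the affine Grassmannian. At the generic point of the divisor $[\al+k\hbar]=0$, this class comes from the fixed locus of the torus $\ker(\al+k\hbar)$. That locus is a disjoint union of points and of projective lines with tangent weights $\pm(\al+k\hbar)$. These contribute at most simple poles.
\end{proof}

\subsection{Graded traces and vertex functions}\label{ss:quantum}

Let $\nu$ be generic. Let $\Gamma\subset\bZ^{Q_0}$ be the monoid generated by the $\bar d$ with $0<d<v$ and $\nu(d)>0$. For the product of determinants, with all $v_i>0$, it is $\bN^{Q_0}$. Let $\fm\subset\bC[\Gamma]$ be spanned by the $z^\beta$ with $\beta\ne0$. The notation $[[z]]$ means tensoring with $\bC[\Gamma]$ and completing at $\fm$.

Following \cite{KMP,DKK}, let $\GrTr^{\rm rat}(\cA)$ be the quotient of $\cA_0\otimes\bC[\Gamma]$ by the $\bC[\Gamma]$-span of
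\begin{equation}\label{eq:trace}
AA'-z^\beta A'A,\qquad A\in\cA_{-\beta},\quad A'\in\cA_\beta,\quad\beta\in\Gamma.
\end{equation}
Let $\GrTr(\cA)$ be its $\fm$-adic completion.

Let $\bC^\times_\ep$ rotate $\bP^1$, with fixed points $p_0,p_\infty$. We choose $\ep$ so that a line bundle of degree $k$ with weight $w$ at $p_\infty$ has weight $w-k\ep$ at $p_0$. A subscript $\ep$ means tensoring with $\bE_{\bC^\times_\ep}(\pt)$.

The vertex $V(\tau)$ counts quasimaps $\bP^1\dashrightarrow X$ that are nonsingular at $p_\infty$, with $\tau$ inserted at $p_0$, pushed forward by evaluation at $p_\infty$. The capped vertex $\hV(\tau)$ uses quasimaps relative to $p_\infty$. The counts use the virtual class in case (H), and the symmetrized virtual structure sheaf in case (K). As usual, we absorb into $z$ a sign, and in case (K) a monomial, raised to the degree of the polarization. Proposition \ref{prop:vertex} fixes this normalization. We also normalize the degree zero term of $V(1)$ to be $1$.

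We use the following standard facts \cite[Section 7]{Oko}, \cite{PSZ}, \cite{DKK}:
\begin{equation}\label{eq:capping}
\hV(\tau)\in\bE_\sT(X)_\ep[[z]],\qquad\hV(\tau)\equiv\tau|_X\pmod\fm,\qquad\hV(\tau)=\Psi\,V(\tau),
\end{equation}
where the capping operator $\Psi$ does not depend on $\tau$. In particular the $\hV(\tau_j)$ form a basis, both before and after setting $\ep=\hbar$. This specialization is written $q=2\hbar$ in \cite{DKK}.

\section{Shuffle algebra and tautological relations}\label{sec:shuffle}

In this section $\nu$ is regular. The main results are Theorem \ref{thm:relations} and Proposition \ref{prop:Phi}. We fix a total order $\succ$ on $\bZ^I$, compatible with addition, such that $\nu(c)>\nu(c')$ implies $c\succ c'$.

\subsection{The integral shuffle algebra}

Put $\zeta(x,y)=\kappa(x,y)\,\kappa(y,x+\hbar)$. For disjoint sets of slots let $\zeta(S,S')=\prod_{a\in S,\,b\in S'}\zeta(x_a,x_b)$. Then
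\begin{equation}\label{eq:zeta}
\zeta_S:=\zeta(S,S^c)=\frac{\prod_{\chi(\la_S)=1}[\chi]\prod_{\chi(\la_S)=-1}[\chi-\hbar]}{\prod_{\al(\la_S)=1}[\al]\prod_{\al(\la_S)=-1}[\al-\hbar]}.
\end{equation}
For symmetric rational functions $\vp,\vp'$ of dimensions $c$ and $d-c$, put
\[
\vp*\vp'=\sum_{S\subset\Sigma_d,\ |S|=c}\vp(x_S)\,\vp'(x_{S^c})\,\zeta_S.
\]
Let $\cS_d$ be the $\kk$-span of the \emph{words}
\begin{equation}\label{eq:word}
f_1*\dots*f_k=\sum_{\substack{\Sigma_d=B_1\sqcup\dots\sqcup B_k\\|B_r|=d_r}}\ \prod_rf_r(x_{B_r})\prod_{r<s}\zeta(B_r,B_s),\qquad f_r\in R_{d_r},\quad\sum d_r=d.
\end{equation}
It contains $R_d$. It is torsion free over $\kk$, since it consists of rational functions. If $\nu(d)=0$, put
\[
U_d=\sum_{0<c<d,\ \nu(c)>0}\cS_c*\cS_{d-c}.
\]

\subsection{Division}

\begin{prop}\label{prop:division}
If $\nu(d)=0$, then $\cS_d\cap\bF U_d=U_d$.
\end{prop}

\begin{proof}
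Write $U^c=\cS_c*\cS_{d-c}$, and let $U^{\succeq c}$, $U^{\succ c}$ be the evident sums. For each $c$ with $\nu(c)>0$ we construct a $\kk$-linear map $\Pi_c$ such that
\begin{equation}\label{eq:Pi}
\Pi_c(\cS_d)\subset U^c,\qquad(1-\Pi_c)(U^{\succeq c})\subset U^{\succ c}.
\end{equation}
This suffices. Indeed, let $\vp\in\cS_d$ and $t\vp\in U^{\succeq c}$ with $0\ne t\in\kk$. Then $\vp'=\vp-\Pi_c\vp$ is congruent to $\vp$ modulo $U_d$, and $t\vp'\in U^{\succ c}$. After finitely many steps we reach an element killed by $t$, which is zero.

\emph{Polynomial parts.} Let $|S|=c$. Translate the variables of $S$ by a new variable $u$ if $c$ is unframed, and those of $S^c$ otherwise. A rational function $g$ becomes a function of $u$. In case (H), take its polynomial part in $u$. In case (K), take the unique Laurent polynomial in $e^u$ whose difference with it is regular at $e^u=0$ and vanishes at $e^u=\infty$. Then set $u=0$, and call the result $\{g\}_S$.

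This operation fixes $\tR_d$, commutes with the stabilizer of $S$ in $W_d$, and is linear over functions unchanged by the translation. Suppose that the denominator of $g$ is a product of factors $[\pm(x_a-x_b)+w]$, with $a\in S$, $b\notin S$ and $w$ a character of $\sT$. The leading coefficient of such a factor in $u$ is a unit, and in case (K) both extreme coefficients are units. So $\{g\}_S\in\tR_d$. Define
\[
\Pi_c\vp=\sum_{|S|=c}\zeta_S\,\{\vp/\zeta_S\}_S.
\]

\emph{Action on a word.} In \eqref{eq:word} put $B'_r=B_r\cap S$ and $B''_r=B_r\setminus S$. The corresponding term of $\vp/\zeta_S$ is
\[
g\cdot\prod_{r<s}\zeta(B'_r,B'_s)\zeta(B''_r,B''_s),\qquad g=\zeta_S^{-1}\prod_rf_r(x_{B_r})\prod_{r<s}\zeta(B'_r,B''_s)\zeta(B''_r,B'_s).
\]
The factor multiplying $g$ is unchanged by the translation. By the above, $\{g\}_S$ is a polynomial, symmetric in each $B'_r$ and each $B''_r$. Sum over all $S$ and $B_\bullet$ with given $d'_r=|B'_r|$ and $d''_r=|B''_r|$. The result lies in
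\begin{equation}\label{eq:type}
R_{d'_1}*\dots*R_{d'_k}*R_{d''_1}*\dots*R_{d''_k}.
\end{equation}
Since $\sum d'_r=c$, this proves the first inclusion in \eqref{eq:Pi}.

For the second, suppose that $c'=d_1+\dots+d_j\succeq c$ for some $j$. Such words span $U^{\succeq c}$. The space \eqref{eq:type} lies in both $U^{c_1}$ and $U^{c_2}$, where
\[
c_1=d'_1+\dots+d'_j,\qquad c_2=c+d''_1+\dots+d''_j.
\]
As $c_1+c_2=c+c'$, it lies in $U^{\succ c}$ unless $c_1=c_2=c'=c$. If $c'\succ c$, both $\vp$ and $\Pi_c\vp$ therefore lie in $U^{\succ c}$. If $c'=c$, the exceptional terms are those with $S=B_1\cup\dots\cup B_j$. For them $g=\prod f_r$ is already a polynomial, so they add up to $\vp$. Hence $\Pi_c\vp\equiv\vp$ modulo $U^{\succ c}$.
\end{proof}

\subsection{The kernel of the Kirwan map}

In this subsection a \emph{class} on $\mu_d^{-1}(0)$ is an element of the $G_d\times\sT$-equivariant Chow group in case (H), and of the Grothendieck group of equivariant coherent sheaves in case (K). For a class $\sigma$, let $\langle\sigma\rangle$ be its direct image in $Z_d$, viewed in $R_d$ and divided by $\eu(\g_d\otimes\bC_\hbar)$. Let $\cH_d$ be the set of all $\langle\sigma\rangle$. For $f\in R_d$ we have $\langle f\cap[\mu_d^{-1}(0)]^{\rm vir}\rangle=f$, so $R_d\subset\cH_d$.

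We recall the Hall product \cite{YZ}. Let $|S|=c$ and $\la=\la_S$, and let $P$ have Lie algebra $\g_d^{\la\le0}$. A point of $Z_d^{\la\le0}$ is a representation $V$ in which $S^c$ spans a subrepresentation $V'$. Over $Y=\mu_c^{-1}(0)\times\mu_{d-c}^{-1}(0)$, the moment map is a family of linear maps
\begin{equation}\label{eq:linear}
Z_d^{\la<0}\longrightarrow\g_d^{\la<0}\otimes\bC_\hbar.
\end{equation}
Their kernels make up $\mu_d^{-1}(0)\cap Z_d^{\la\le0}$. By the trace pairing, the cokernel at $(V/V',V')$ is dual to $\Hom(V',V/V')$.

Given a class $\sigma$ on $Y$, pull it back to $Y\times Z_d^{\la<0}$, take the refined intersection with the zero locus of \eqref{eq:linear}, induce from $P$ to $G_d$, and push forward to $\mu_d^{-1}(0)$. Call the result $h(\sigma)$. By localization on $G_d/P$, the function $\langle h(\sigma)\rangle$ is the sum over $|S|=c$ of
\[
\langle\sigma\rangle\cdot\frac{\eu(Z_d^{\la>0})}{\eu(\g_d^{\la>0})\,\eu(\g_d^{\la>0}\otimes\bC_\hbar)}.
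\]
The fraction equals $\zeta_S$ up to a unit of $R_c\otimes_\kk R_{d-c}$. Hence $\cH_c*\cH_{d-c}\subset\cH_d$.

Negu\c t proved that for any quiver, and for the torus $\sT$ used here, the preprojective Hall algebra tensored with $\bF$ is generated by its components of total dimension one. This is \cite{Neg1} in K-theory and \cite{Neg2} in Borel--Moore homology. We apply it to the quiver with vertex set $I$. The moment map equation at $\infty$ follows from the others by taking traces, and the additional central $\bC^\times$ acts trivially. We conclude that
\begin{equation}\label{eq:sandwich}
\cS_d\subset\cH_d\subset\bF\cS_d.
\end{equation}

\begin{lem}\label{lem:unstable}
Let $\nu(d)=0$. If a class $\sigma$ on $\mu_d^{-1}(0)$ vanishes on the semistable locus, then $\langle\sigma\rangle\in\bF U_d$.
\end{lem}

\begin{proof}
For $V\in\mu_d^{-1}(0)$, let $c(V)$ be the $\succ$-largest dimension vector of a quotient $V/V'$. The loci $c(V)\succeq c$ are closed, and $V$ is unstable exactly when $\nu(c(V))>0$.

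The subrepresentation $V'$ is unique. Indeed, if $V''$ is another one, the codimensions of $V'\cap V''$ and $V'+V''$ add up to $2c(V)$, so both equal $c(V)$. Also $\Hom(V',V/V')=0$, because a map of rank $r\ne0$ would give quotients of dimensions $c(V)\pm r$.

It follows that the stratum $c(V)=c$ is $G_d\times^PO$, where $O$ is open in $\mu_d^{-1}(0)\cap Z_d^{\la\le0}$ and lies over the locus where \eqref{eq:linear} is surjective. So $O$ is open in a vector bundle over an open subset of $Y$. By excision and homotopy invariance, each class on the stratum is the restriction of some $h(\sigma')$, and $h(\sigma')$ is supported on $c(V)\succeq c$. By induction over the strata, $\sigma$ is a sum of classes $h(\sigma')$ with $\nu(c)>0$.

The embedding of $Y$ in $Z_c\times Z_{d-c}$ factors through $\mu_c^{-1}(0)\times Z_{d-c}$ and through $Z_c\times\mu_{d-c}^{-1}(0)$. For subspaces $E_i\subset E'_i$ over a field, $(E_1\otimes E'_2)\cap(E'_1\otimes E_2)=E_1\otimes E_2$. Therefore $\langle\sigma'\rangle\in\bF\cH_c\otimes_\bF\bF\cH_{d-c}$. Now apply \eqref{eq:sandwich}.
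\end{proof}

\begin{thm}\label{thm:relations}
\begin{enumerate}
\item[(a)] We have $J\subset U_v$ and $\cS_v=\sum_j\kk\tau_j+U_v$.
\item[(b)] If $\nu(d)=0$ and $\mu_d^{-1}(0)$ has no semistable point, then $\cS_d=U_d$.
\end{enumerate}
\end{thm}

\begin{proof}
If $\tau\in J$, then $\tau\cap[\mu^{-1}(0)]^{\rm vir}$ vanishes on the semistable locus by (X1). So $\tau\in U_v$, by Lemma \ref{lem:unstable} and Proposition \ref{prop:division}. Any $\vp\in\cS_v$ equals $\langle\sigma\rangle$ for some class $\sigma$, and $\sigma|_X=\sum t_j\tau_j|_X$ with $t_j\in\kk$. The same argument gives $\vp-\sum t_j\tau_j\in U_v$. It also gives (b).
\end{proof}

\subsection{From shuffles to monopoles}

\begin{prop}\label{prop:Phi}
There are $\kk$-linear maps $\Phi\colon\cS_d\to\cA_{-\bar d}$, for $0\le d\le v$, such that $\Phi(f)=M_{d,f}$ for $f\in R_d$, and
\[
\Phi(\vp*\vp')=\begin{cases}\Phi(\vp)\,\Phi(\vp')&\text{if $\vp$ is unframed},\\ \Phi(\vp)\,\Phi(\vp'(x+\hbar))&\text{if $\vp$ is framed}.\end{cases}
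\]
\end{prop}

\begin{proof}
Send the word $\vp=f_1*\dots*f_k$ to $M_{d_1,f'_1}\cdots M_{d_k,f'_k}$. Here $f'_r=f_r(x+\hbar)$ if an earlier $d_s$ is framed, and $f'_r=f_r$ otherwise. We must show that this operator is obtained from the function $\vp$ by a linear rule.

Expand the product as a sum over sequences of subsets $S_r\subset\Sigma$ with $|S_r|=d_r$. Put $n_a^r=\#\{s<r:a\in S_s\}$. Since $\kappa$ depends only on differences, the term of $S_\bullet$ is $A(S_\bullet)D^{\sum\la_{S_r}}$, where
\[
A(S_\bullet)=\prod_r\Bigl(f_r\bigl((x_a+n_a^r\hbar)_{a\in S_r}\bigr)\prod_{a\in S_r,\ b\notin S_r}\kappa(x_a+n_a^r\hbar,\,x_b+n_b^r\hbar)\Bigr).
\]
Fix $\ell=\sum_r1_{S_r}\in\bN^\Sigma$, which determines the exponent of $D$.

Label the variables of $\vp$ as $y_{a,l}$, with $0\le l<\ell_a$. Multiply $\vp$ by $\prod_{a}\prod_{l\ge1}[y_{a,l}-y_{a,l-1}-\hbar]$, and then put $y_{a,l}=x_a+l\hbar$. A term of \eqref{eq:word} survives only if every $(a,l-1)$ lies in an earlier block than $(a,l)$. Such terms correspond to the sequences $S_\bullet$ with sum $\ell$, by $B_r=\{(a,n_a^r):a\in S_r\}$.

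In such a term, fix a variable $y$ of the block $B_r$ and a slot $b\in\Sigma$. Collect the factors $\kappa(y,\cdot)$ that come from the pairs $(b,l)$. A pair in an earlier block gives $\kappa(y,x_b+(l+1)\hbar)$, and a pair in a later block gives $\kappa(y,x_b+l\hbar)$. So the second argument runs once through $x_b+\hbar,\dots,x_b+(\ell_b-1)\hbar$. In addition it takes the value $x_b+n_b^r\hbar$ if $b\notin S_r$ and $\ell_b>0$. The specialization of $\vp$ is therefore $C_\ell\sum_{S_\bullet}A(S_\bullet)$, with
\[
C_\ell=\prod_{(a,l)}\frac{\prod_b\prod_{l'=1}^{\ell_b-1}\kappa(x_a+l\hbar,\,x_b+l'\hbar)}{\prod_{b:\,\ell_b=0}\kappa(x_a+l\hbar,\,x_b)}.
\]
Here the denominators $[0]$, which we have cleared, are omitted. The factor $C_\ell$ is nonzero and does not depend on the word. This is the required linear rule.
\end{proof}

\section{The quantum $D$-module as a twisted cocenter}\label{sec:vertex}

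In this section and the next, $\nu$ is generic.

\subsection{An integral formula for the vertex}

Define $\psi_k(w)$ for $k\in\bZ$ by $\psi_0=1$ and
\[
\psi_{k+1}(w)=\psi_k(w)\,\frac{[w-k\ep-\hbar]}{[w-(k+1)\ep]}.
\]
Put
\[
I_\la=\frac{\prod_\chi\psi_{\chi(\la)}(\chi)}{\prod_\al\psi_{\al(\la)}(\al)},\qquad\Omega=\prod_\al[\al][\al-\hbar].
\]
For $d=v$, each term of \eqref{eq:word} lies in $\Omega^{-1}\tR$. For $\gamma\in R$ and $\vp\in\Omega^{-1}\tR_\ep$ put
\begin{equation}\label{eq:V}
\cV_\gamma(\vp)=\sum_\la z^{\bar\la}\int_{Z\git T}\gamma\,\Omega\,I_\la\,\vp(x-\la\ep).
\end{equation}

We check that this makes sense. For $k=\al(\la)$, the root $\al$ contributes to the integrand the factor
\[
\frac{[\al][\al-\hbar]}{\psi_k(\al)\,[\al-k\ep][\al-k\ep-\hbar]}.
\]
The only factor of $\psi_k(w)$ free of $\ep$ is in the numerator. It is $[w-\hbar]$ for $k>0$ and $[w]$ for $k<0$. So after cancellation all denominators of the integrand involve $\ep$. We expand them in $\ep^{-1}$ in case (H), or in $e^{-\ep}$ in case (K), and integrate coefficientwise. The factors $\psi_{\chi(\la)}(\chi)$ make the integrand divisible by $\eu(Z^{\la<0})$, the class of $Z^{\la\ge0}\git T$. By Lemma \ref{lem:toric}, only $\bar\la\in\Gamma$ occur in \eqref{eq:V}, each for finitely many $\la$.

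The next statement is the usual integral formula for the vertex (compare \cite{AO}).

\begin{prop}\label{prop:vertex}
For $\gamma,\tau\in R$, the series $\int_X\gamma\,V(\tau)$ equals $\cV_\gamma(\tau)$ times a fixed nonzero scalar.
\end{prop}

\begin{proof}
Localize with respect to $\bC^\times_\ep$. A fixed quasimap has underlying bundle $\mathcal O(\la)$ with $\la$ dominant. It is determined by its value at $p_\infty$, which is a stable point of $\mu^{-1}(0)\cap Z^{\la\ge0}$, modulo the parabolic $P$ with Lie algebra $\g^{\la\ge0}$.

The virtual tangent space is the cohomology of the virtual bundle on $\bP^1$ associated with $Z-\g-\g\otimes\bC_\hbar$. A line bundle with weight $w$ at $p_\infty$ and degree $k\ge0$ has $H^0$ with weights $w,w-\ep,\dots,w-k\ep$. For $k<0$ it has $H^1$ with weights $w+\ep,\dots,w+(-k-1)\ep$. Thus the fixed part of the obstruction theory presents the fixed locus as the zero locus of $\mu$, viewed as a section of $\g^{\la\ge0}\otimes\bC_\hbar$ on $(Z^{\la\ge0})^s/P$. The descendant restricts to $\tau(x-\la\ep)$.

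Apply Lemma \ref{lem:abelian}, and push forward to $Z\git T$. With the unsymmetrized virtual class, the contribution of $\la$ is
\[
\frac{[\hbar]^{\dim T}}{|W_\la|}\int_{Z\git T}\gamma\,\tau(x-\la\ep)\prod_\al[\al][\hbar-\al]\cdot I'_\la.
\]
Here $I'_\la$ is defined like $I_\la$, with $[\hbar-w+k\ep]$ in place of $[w-k\ep-\hbar]$.

In case (H), this replacement multiplies $\psi_k$ by $(-1)^k$. In case (K), symmetrization replaces each $[u]$ by $e^{u/2}-e^{-u/2}$, and the two changes together multiply $\psi_k$ by $(-e^{(\ep-\hbar)/2})^k$. The twist by the polarization adds a fixed power of $e^{\ep/2}$ per unit of degree. Since $\sum_\al\al(\la)=0$, the total discrepancy is a constant raised to the power $\sum_\chi\chi(\la)$. This exponent is linear in $\bar\la$, and the discrepancy is the factor absorbed into $z$ in Section \ref{ss:quantum}. Finally, the sum over dominant $\la$ with weights $|W_\la|^{-1}$ is $|W|^{-1}$ times the sum over all $\la$.
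\end{proof}

\subsection{The presentation}

For unframed $d$ with $0<d<v$, and for $\vp\in\cS_d$ and $\vp'\in\cS_{v-d}$, consider the element
\begin{equation}\label{eq:cyclic}
\vp*\vp'-z^d\,\vp'*\vp(x-\ep),
\end{equation}
multiplied by $z^{-d}$ if $\nu(d)<0$. Let $\cC$ be the $\fm$-adic completion of the quotient of $\cS_{v,\ep}\otimes\bC[\Gamma]$ by the $\kk_\ep[\Gamma]$-span of these elements.

\begin{thm}\label{thm:cocenter}
The module $\cC$ is free over $\kk_\ep[[z]]$ with basis $\tau_1,\dots,\tau_n$. There is an isomorphism $\cC\simeq\bE_\sT(X)_\ep[[z]]$ sending each $\tau\in R$ to $\hV(\tau)$.
\end{thm}

\begin{proof}
The shift $\vp\mapsto\vp(x-\ep)$ is an automorphism of $\cS_{d,\ep}$. So modulo $\fm$ the relations span $U_{v,\ep}$. By Theorem \ref{thm:relations}(a) and completeness, the $\tau_j$ generate $\cC$.

Next we show that $\cV_\gamma$ kills \eqref{eq:cyclic}. The definition of $\psi_k$ and formula \eqref{eq:zeta} give
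\[
I_{\la+\la'}(x)=I_\la(x)\,I_{\la'}(x-\la\ep),\qquad I_{\la_S}(x)=\frac{\zeta_{S^c}(x)}{\zeta_S(x-\la_S\ep)}.
\]
For $|S|=d$, substituting $\la+\la_S$ for $\la$ in \eqref{eq:V} therefore yields
\[
\cV_\gamma\bigl(\vp(x_S)\,\vp'(x_{S^c})\,\zeta_S\bigr)=z^d\,\cV_\gamma\bigl(\vp'(x_{S^c})\,\vp(x_S-\ep)\,\zeta_{S^c}\bigr).
\]
Summing over $S$ proves the claim.

Suppose that $\tau\in R_\ep[[z]]$ vanishes in $\cC$. Then $\int_X\gamma V(\tau)=0$ for all $\gamma\in R$, by Proposition \ref{prop:vertex}. The localized Poincar\'e pairing is nondegenerate, so $V(\tau)=0$ by (X2). By \eqref{eq:capping}, $\hV(\tau)=0$. Thus $\hV$ descends to $\cC$, and it sends the generators $\tau_j$ to a basis.
\end{proof}

\section{Graded traces from toric integrals}\label{sec:traces}

The goal of this section is Theorem \ref{thm:lower}. All integrals here are taken in ordinary, nonequivariant cohomology, also in case (K).

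\subsection{Fixed points of the flavor torus}

Let $\eta\colon F\to T$ be a homomorphism, and let $F$ act on $N$ through $(\eta,\mathrm{id})$. Let $N'$ be the fixed subspace and $Z'=T^*N'$. Let $G'$ be the centralizer of $\eta$, with Weyl group $W'$.

The pair $(G',N')$ is a quiver theory with the same slots, and $\nu$ is generic for it. Its quiver varieties $X_\eta$, for $\eta$ modulo $W$, give a decomposition $X^F=\bigsqcup X_\eta$; see \cite[Propositions 2.3, 2.13]{DK} and their proofs. The new quiver has no oriented cycles, since a nonempty sum of the $m_e$ is nonzero.

For a cocharacter $\la$ of $T$ put $\rho_\la(t)=(t^{-\la},t)\in T\times\bC^\times_\hbar$. Let $X_{\eta,\la}\subset X_\eta$ be the image of the $\rho_\la$-fixed stable points. These varieties, for $\la$ modulo $W'$, decompose the $\bC^\times_\hbar$-fixed locus of $X_\eta$. Write $\xi_a$ for the nonequivariant Chern roots. By (X1), (X2) and the localization theorem, $\sum_\eta\dim H^*(X_\eta)=n$, and the maps
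\begin{equation}\label{eq:localKirwan}
\bC[\xi]^{W'}\to H^*(X_\eta),\qquad\bC[\xi]^{W'_\la}\to H^*(X_{\eta,\la})
\end{equation}
are surjective.

Let $L_\la=(Z')^{\rho_\la\le0}$. For each weight $\chi$ of $N'$, it contains the line of weight $\chi$ if $\chi(\la)\ge0$, and the dual line otherwise. In particular $L_\la\subset Z^{\la\ge0}$.

A $T$-invariant monomial on $L_\la$ has nonpositive degree for $\rho_\la$, and this is its degree in the dual coordinates. So it involves only $N'$, and it is constant because there are no oriented cycles. Hence $L_\la\git T$ is a smooth projective toric variety, possibly empty.

\subsection{Construction of traces}

For $f\in\Frac\tR$, let $f|_\la$ be the result of substituting $x=\eta-\la\hbar+\xi$. We view it in the fraction field of $\bF[[\xi]]$.

The element $[\al+k\hbar]|_\la$ is a unit unless $\al$ is a root of $G'$ and $k=\al(\la)$. In that case it is a unit times $\al(\xi)$. Likewise, $[\chi-k\hbar]|_\la$ is a unit unless $\chi$ is a weight of $N'$ and $k=-\chi(\la)$. In that case it is a unit times $\chi(\xi)$, the gauge part of $\chi$.

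Let $\Delta=\prod\al(\xi)$, the product over the positive roots of $G'$. By Lemma \ref{lem:poles}, $\Delta\cdot A_\omega|_\la$ is a power series for all $A\in\cA$ and all cocharacters $\omega,\la$. Let $s(\la)$ be the number of weights of $N'$ that are negative on $\la$. For $p\in\bF[\xi]^{W'}$ define
\begin{equation}\label{eq:Tr}
\Tr_{\eta,p}(A)=\sum_\la(-1)^{s(\la)}z^{\bar\la}\int_{L_\la\git T}p\,\Delta^2\,A_0|_\la,
\end{equation}
where $A_0$ is the coefficient of $D^0$. By Lemma \ref{lem:toric}, this is an element of $\bF[[z]]$.

\begin{prop}\label{prop:trace}
If $A\in\cA_{-\beta}$ and $A'\in\cA_\beta$, then $\Tr_{\eta,p}(AA')=z^\beta\Tr_{\eta,p}(A'A)$.
\end{prop}

\begin{proof}
Fix $\la$, and fix $\omega$ with $\bar\omega=\beta$. The function $g=A_\omega|_{\la+\omega}\cdot A'_{-\omega}|_\la$ is a term of $(AA')_0|_{\la+\omega}$ and a term of $(A'A)_0|_\la$. This matches all terms on the two sides. It is thus enough to show that
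\begin{equation}\label{eq:wall}
(-1)^{s(\la+\omega)}\int_{L_{\la+\omega}\git T}p\Delta^2g=(-1)^{s(\la)}\int_{L_\la\git T}p\Delta^2g.
\end{equation}

Let $\Xi$ be the set of weights of $N'$ that are negative on exactly one of $\la$ and $\la+\omega$. Apply Lemma \ref{lem:poles}. The series $\Delta A_\omega|_{\la+\omega}$ is divisible by the product of the $\chi(\xi)$ with $\chi(\la+\omega)<0\le\chi(\la)$. The series $\Delta A'_{-\omega}|_\la$ is divisible by the product of those with $\chi(\la)<0\le\chi(\la+\omega)$. So $\Delta^2g=g'\prod_{\chi\in\Xi}\chi(\xi)$ for a power series $g'$.

In each of the two toric varieties, $\prod_\Xi\chi(\xi)$ is the class of $(L_\la\cap L_{\la+\omega})\git T$, with one sign for each dual coordinate set to zero. Hence both sides of \eqref{eq:wall} equal
\[
(-1)^{s}\int_{(L_\la\cap L_{\la+\omega})\git T}p\,g',
\]
where $s$ counts the weights of $N'$ that are negative on both cocharacters.
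\end{proof}

\subsection{Independence}

The coefficient of $z^\beta$ in \eqref{eq:Tr}, as a functional on $R\otimes_\kk\bF$, depends only on finite jets at finitely many points $\eta-\la\hbar$ with $\bar\la=\beta$. These sets of points are disjoint for different pairs $(\eta\bmod W,\beta)$.

\begin{prop}\label{prop:nonzero}
If $\Tr_{\eta,p}$ vanishes on $R$, then $p=0$ in $H^*(X_\eta,\bF)$.
\end{prop}

\begin{proof}
Two points $\eta-\la\hbar$ are $W$-conjugate exactly when the cocharacters are $W'$-conjugate. In that case their terms in \eqref{eq:Tr} agree on $R$. The stabilizer of $\eta-\la\hbar$ is $W'_\la$. An element of $R\otimes\bF$ can have any prescribed invariant jets at finitely many distinct orbits. So the hypothesis gives
\begin{equation}\label{eq:vanish}
\int_{L_\la\git T}p\,f\,\Delta^2=0\qquad\text{for all $\la$ and all }f\in\bC[\xi]^{W'_\la}.
\end{equation}

Let $\fL\subset X_\eta$ be the fibre over $0$ of the map to the affine quotient. As there are no oriented cycles, $\bC^\times_\hbar$ contracts that quotient to $0$. So $\fL$ is projective, it consists of the points with a limit as $t\to\infty$, and $H^*(X_\eta)=H^*(\fL)$. It is the disjoint union of the Bia\l ynicki-Birula cells $\fL_\la$ of points with limit in $X_{\eta,\la}$.

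Let $P_\la\subset G'$ have Lie algebra $(\g')^{\la\ge0}$, with nilradical $\fn_\la$. It preserves $L_\la$, and $\mu(L_\la)\subset\fn_\la$ by comparing $\rho_\la$-weights. The smooth variety $L_\la^s/P_\la$ is projective, since it is proper over $(Z')^s/G'$ and all invariant functions are constant on it. Let $\Lambda_\la$ be the zero locus on it of the section $\mu$ of $\fn_\la$, and let $\pi\colon\Lambda_\la\to\fL$ be the natural map.

Apply Lemma \ref{lem:abelian} to $(G',N')$ and set the equivariant parameters to zero. We get
\[
\int_{[\Lambda_\la]^{\rm vir}}p\,f=\int_{L_\la^s/P_\la}p\,f\,\eu(\fn_\la)=\pm\frac1{|W'_\la|}\int_{L_\la\git T}p\,f\,\Delta^2.
\]
By \eqref{eq:vanish}, it remains to prove that the classes $\pi_*(f\cap[\Lambda_\la]^{\rm vir})$ span $H_*(\fL)$.

For $y\in L_\la$ put $y_0=\lim_{t\to\infty}\rho_\la(t)y$. Let $\Lambda_\la^\circ\subset\Lambda_\la$ be the open set where $y_0$ is stable. The torus $\bC^\times_\hbar$ contracts it to $X_{\eta,\la}$. At $y_0$ the differential of $\mu$ is surjective and $\rho_\la$-equivariant. Hence $\Lambda_\la^\circ$ is cut out transversally, and its tangent space at $y_0$ is the nonpositive weight part of $TX_\eta$. The equivariant map $\pi\colon\Lambda_\la^\circ\to\fL_\la$ is thus the identity on $X_{\eta,\la}$ and \'etale along it. Both spaces contract to $X_{\eta,\la}$, so this map is an isomorphism.

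Define the \emph{height} of a point of $\fL$, represented by $y$, as the supremum of $j/k$ over the semi-invariants $s$ of weight $k\nu$ and $\bC^\times_\hbar$-degree $j$ with $s(y)\ne0$. The points of height at most a given number form a closed set. We have
\[
s(\rho_\la(t)y)=t^{\,j-k\nu(\la)}s(y).
\]
So a point of $\Lambda_\la$ has height at most $\nu(\la)$, with equality exactly when $y_0$ is stable. Therefore $\fL_\la$ has height $\nu(\la)$, and $\pi(\Lambda_\la\setminus\Lambda^\circ_\la)$ has smaller height.

Filter $\fL$ by height. The class $\pi_*(f\cap[\Lambda_\la]^{\rm vir})$ is supported in height at most $\nu(\la)$. On the locus of height exactly $\nu(\la)$ it restricts to $f\cap[\fL_\la]$. By \eqref{eq:localKirwan}, such restrictions span the Borel--Moore homology of that locus. The long exact sequences of the filtration finish the proof.
\end{proof}

\begin{thm}\label{thm:lower}
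There are $n$ homomorphisms $\GrTr(\cA)\to\bF[[z]]$ of $\kk[[z]]$-modules that are linearly independent over $\bF[[z]]$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:trace}, each $\Tr_{\eta,p}$ defines such a homomorphism. For each $\eta$ modulo $W$, choose a subspace of $\bF[\xi]^{W'}$ that maps isomorphically onto $H^*(X_\eta,\bF)$. On it $p\mapsto\Tr_{\eta,p}|_R$ is injective, by Proposition \ref{prop:nonzero}.

Order the monomials $z^\beta$ by $\succ$. By Gaussian elimination, the subspace has a basis such that those traces whose lowest term on $R$ has a given exponent $\beta$ have independent lowest coefficients. Lowest coefficients with different $(\eta,\beta)$ have disjoint supports. So we obtain $n$ traces whose lowest coefficients are independent over $\bF$. In a nontrivial $\bF[[z]]$-linear combination of these traces, the lowest term cannot cancel.
\end{proof}

\section{Proofs of the Hikita conjectures}\label{sec:proofs}

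\subsection{The quantum conjecture}

\begin{thm}\label{thm:quantum}
Let $\nu$ be generic. In cases (H) and (K), there is an isomorphism of $\kk[[z]]$-modules
\[
\GrTr(\cA)\simeq\bE_\sT(X)[[z]]
\]
sending the class of each $\tau\in R$ to $\hV(\tau)|_{\ep=\hbar}$. In particular, Conjecture \ref{conj} holds.
\end{thm}

\begin{proof}
By Proposition \ref{prop:Phi}, at $\ep=\hbar$ the map $\Phi$ sends \eqref{eq:cyclic} to
\[
\Phi(\vp)\Phi(\vp')-z^d\,\Phi(\vp')\Phi(\vp).
\]
This has the form \eqref{eq:trace}, after multiplication by $-z^{-d}$ if $\nu(d)<0$. So we get a map $\cC\to\GrTr(\cA)$ that sends $\ep$ to $\hbar$ and each $\tau\in R$ to its class.

In Lemma \ref{lem:generation}, a nonempty ordered product of weight zero has $\nu(d_1)>0$, since $\nu$ is generic. It therefore vanishes in $\GrTr(\cA)$ modulo $\fm$. By completeness, $R[[z]]$ maps onto $\GrTr(\cA)$. By Theorem \ref{thm:cocenter}, the $n$ elements $\tau_j$ generate $\GrTr(\cA)$ over the domain $\kk[[z]]$. By Theorem \ref{thm:lower}, they form a basis.

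Given $\tau\in R$, write $\tau=\sum t_j\tau_j$ in $\cC$, with $t_j\in\kk_\ep[[z]]$. Then $\hV(\tau)=\sum t_j\hV(\tau_j)$, and $\tau=\sum t_j|_{\ep=\hbar}\,\tau_j$ in $\GrTr(\cA)$. So the isomorphism defined on bases by $\tau_j\mapsto\hV(\tau_j)|_{\ep=\hbar}$ has the required property.
\end{proof}

\subsection{The quantized conjectures}

\begin{thm}\label{thm:B-algebra}
Let $\nu$ be regular. In cases (H) and (K), the map $R\to B^\nu(\cA)$ is surjective with kernel $J$. Hence $B^\nu(\cA)\simeq\bE_\sT(X)$ as $R$-algebras, and in case (H) the isomorphism is graded.
\end{thm}

\begin{proof}
By Proposition \ref{prop:Phi}, $\Phi(U_d)\subset\cI^\nu$ whenever $\nu(d)=0$. So $J\subset\cI^\nu$ by Theorem \ref{thm:relations}(a).

For the opposite inclusion, let $\nu'$ be a multiple of a small generic perturbation of $\nu$. It gives the same $X$, and $\nu(d)>0$ implies $\nu'(d)>0$ for $0<d<v$. By \eqref{eq:ideal}, any $\tau\in R\cap\cI^\nu$ vanishes modulo $\fm$ in the module of graded traces for $\nu'$. Theorem \ref{thm:quantum} and \eqref{eq:capping} then give $\tau|_X=0$.

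It remains to prove surjectivity. By Lemma \ref{lem:generation}, it suffices to show that $M_{d,f}\in\cI^\nu$ when $0<d<v$ and $\nu(d)=0$. A direct sum of semistable representations of dimensions $d$ and $v-d$ is semistable and not stable. By regularity, one of $\mu_d^{-1}(0)$ and $\mu_{v-d}^{-1}(0)$ has no semistable point. In the first case $f\in U_d$ by Theorem \ref{thm:relations}(b), so $M_{d,f}=\Phi(f)\in\cI^\nu$.

In the second case, reverse all arrows and replace $\nu$ by $-\nu$. Passing to dual representations preserves semistability. The substitution $x\mapsto-x$, $D^\la\mapsto D^{-\la}$ turns $\kappa(x,y)$ into the function $\kappa(y,x)$ of the reversed quiver. So it exchanges the $R$-span of the monopole operators of type $d$ with the $R$-span of those of type $v-d$. It therefore identifies the two Coulomb branch algebras, and $\cI^\nu$ with $\cI^{-\nu}$. This reduces us to the first case.
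\end{proof}

\subsection{Application: twisted traces}

In cohomology the K\"ahler parameters can be given numerical values. For $t\in(\bC^\times)^{Q_0}$, a \emph{$t$-twisted trace} is a functional satisfying $\Tr(AA')=t^\beta\Tr(A'A)$ for all $\beta$, all $A\in\cA_{-\beta}$ and all $A'$.

\begin{cor}\label{cor:rational}
Consider case (H) with $\nu$ generic. Let $\Lambda$ be obtained from $\bC[\Gamma]$ by inverting $1-z^{\bar d}$ for all $0<d<v$ with $\nu(d)>0$.
\begin{enumerate}
\item[(a)] The module $M=\GrTr^{\rm rat}(\cA)\otimes_{\bC[\Gamma]}\Lambda$ is free over $\kk\otimes\Lambda$ with basis $\tau_1,\dots,\tau_n$.
\item[(b)] Give the $m_e$ any complex values and $\hbar$ any nonzero value. If $t^d\ne1$ for all $0<d\le\bv$, the space of $t$-twisted traces on the specialized algebra has dimension $\dim H^*(X)$.
\end{enumerate}
\end{cor}

\begin{proof}
The module $M$ carries the homological grading, with $\Lambda$ in degree zero. If $\nu(d)>0$, $A\in\cA_{-\bar d}$ and $A'\in\cA_{\bar d}$, then in $M$ we have
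\[
(1-z^{\bar d})\,AA'=z^{\bar d}\,[A',A].
\]
The commutator is divisible by $\hbar$. Apply this to the products in the proof of Lemma \ref{lem:generation}. For dominant $\la\ne0$ with $\bar\la=0$, the image of $\cA_{\le\la}$ in $M$ lies in the $\Lambda$-span of $\cA_{<\la}+\hbar\cA_{\le\la}$. The grading on $\cA_{\le\la}$ is bounded below. So the graded Nakayama lemma and induction on $\la$ show that $R$ spans $M$ over $\Lambda$.

In particular, $M$ is nonnegatively graded. By the same identity and \eqref{eq:ideal}, $M/\hbar M$ is a quotient of $B^\nu(\cA)\otimes\Lambda$. So the $\tau_j$ generate $M$. They are independent because they are independent in $\GrTr(\cA)$. This proves (a).

For $\hbar\ne0$, a twisted trace vanishes on $\cA_\beta$ for $\beta\ne0$, as one sees from commutators with $R$. The trace identity need only be checked when $A$ is one of the generators $M_{d,f}$, whose weights lie in $\pm\Gamma$. So the twisted traces form the dual of the fibre of $M$ at $z=t$ and at the given parameters, and (b) follows.
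\end{proof}

\end{document}
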